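\documentclass[11pt,reqno]{amsproc}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Om}{\Omega}
\newcommand{\Lam}{\Lambda}
\newcommand{\Ham}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dd}{\,d}

\title[Weak solutions for inviscid SQG]
{Weak Solutions for Inviscid SQG\\ with Finite Hamiltonian}
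\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the inviscid surface quasi-geostrophic equation has a global weak solution for every initial datum in the energy space $\dot H^{-1/2}$, in the plane and, with Dirichlet boundary conditions, in any open subset of it. The Hamiltonian equals its initial value at all times, with at most one exception. If the exception occurs, it is shared by every weak solution whose Hamiltonian never exceeds the initial one. In the plane and in smooth bounded domains we also propagate bounds in $L^{4/3,q}$ for $q>2$ and in $L^p$ for $1\le p<4/3$. The proof writes the nonlinearity in terms of a stress controlled by the Hamiltonian with constant one, and cancels defects by wave packets which attain this constant asymptotically.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:introduction}

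The surface quasi-geostrophic (SQG) equation
\begin{equation}\label{eq:sqg}
 \partial_t\theta+u\cdot\nabla\theta=0,\qquad
 u=\nabla^\perp\Lam^{-1}\theta,\qquad \Lam=(-\Delta)^{1/2},
\end{equation}
describes the temperature on the boundary of a rapidly rotating stratified fluid, and shares much of its structure with the three-dimensional Euler equations \cite{CMT}. Smooth solutions rearrange their initial values and keep the Hamiltonian
\[
 \Ham(\theta)=\tfrac12\|\Lam^{-1/2}\theta\|_{L^2}^2
\]
constant. A finite Hamiltonian is enough to define the nonlinearity as a distribution. The nonlinearity is not weakly continuous at this regularity, however, and the existence theory has relied on additional integrability of $\theta$.

Global weak solutions were constructed for $L^2$ data in \cite{Resnick}, for $L^p$ data with $p>4/3$ in \cite{Marchand}, and for $L^2$ data in bounded domains in \cite{CN}. On the torus, Hamiltonian-conserving solutions with $L^{4/3}$ data were obtained in \cite{DLP}; see \cite{DY} for the generalized equations. Constantin, Ignatova and Nguyen \cite{CIN} reached the Lorentz space $L^{4/3,2}$, in the plane and in smooth bounded domains. They also showed that $L^{4/3,q}$ does not embed in $\dot H^{-1/2}$ when $q>2$, so their argument stops at $q=2$. Existence for all data in $\dot H^{-1/2}$ is known in the presence of dissipation \cite{Marchand,Kumar}. Convex integration has produced many weak solutions of \eqref{eq:sqg} \cite{BSV,IM,BJN}, but not conservative solutions with an arbitrary prescribed datum.

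A recent result for the Euler equations is closely related to this paper. Demmel and Wiedemann \cite{DW}, refining \cite{DLS,SW}, proved that every divergence-free $L^2$ field on the torus is the initial value of a weak solution whose energy never exceeds the initial energy and equals it at almost every time. They leave open the case of domains with boundary and the monotonicity of the energy. For other recent existence results for the two-dimensional Euler equations, see \cite{Galeati,Li}.

In this paper we remove all integrability assumptions on the datum for SQG. We obtain conservative solutions for every datum with finite Hamiltonian, in every open set, and we confine a possible failure of conservation to one instant determined by the datum.

\subsection{The equation and functional setting}

Let $\Om\subset\R^2$ be a nonempty open set; $\Om=\R^2$ is allowed. We define $\Lam$ from the Dirichlet Laplacian, so that $\Lam$ is injective and $\|\Lam f\|_{L^2}=\|\nabla f\|_{L^2}$ on its domain $H_0^1(\Om)$. We write $\nabla^\perp=(-\partial_2,\partial_1)$. The energy space $H=\dot H^{-1/2}(\Om)$ consists of the real distributions for which
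\[
 \|\theta\|_H=\sup\bigl\{\langle\theta,\varphi\rangle:\ \varphi\in C_c^\infty(\Om),\ \|\Lam^{1/2}\varphi\|_{L^2}\le1\bigr\}
\]
is finite. It is a separable Hilbert space, mapped isometrically onto $L^2$ by $\Lam^{-1/2}$, and $\Lam H_0^1$ is dense in it. We have $|\langle\theta,\varphi\rangle|\le\|\theta\|_H\|\varphi\|_{H^1}$, so the pairing extends to $\varphi\in H_0^1$. We write $\Ham(f,g)$ for the bilinear form associated with $\Ham(f)=\frac12\|f\|_H^2$, and $H_{\rm w}$ for $H$ with its weak topology.

Let $f^*$ be the decreasing rearrangement of $|f|$. We write $f\prec h$ if $\int_0^sf^*\le\int_0^sh^*$ for all $s>0$. Lorentz norms are defined through $s^{-1}\int_0^sf^*$. Like Lebesgue norms, they are monotone under $\prec$. For $1\le q<\infty$,
\begin{equation}\label{eq:lorentz}
 \|f\|_{L^{4/3,q}}^q\simeq\int_0^\infty\lambda^{q-1}\bigl|\{|f|>\lambda\}\bigr|^{3q/4}\dd\lambda .
\end{equation}
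In any open set the Dirichlet heat kernel is dominated by the Gaussian. The kernel of $\Lam^{-1/2}$ is thus at most $C|x-y|^{-3/2}$, and as in \cite[Proposition 2.1]{CIN},
\begin{equation}\label{eq:embedding}
 \|f\|_H\lesssim\|f\|_{L^{4/3,2}}\lesssim\|f\|_{L^{4/3}} .
\end{equation}

For $\theta\in L^2\cap H$ the velocity belongs to $L^2$, and we set $N(\theta)=-\nabla\cdot(u\theta)$. Proposition~\ref{prop:flux} below shows that $N$ has a unique continuous extension $H\to\mathcal D'(\Om)$.

\begin{definition}[Weak solution]\label{def:weak}
A weak solution of \eqref{eq:sqg} with datum $\theta_0\in H$ is a function $\theta\in C([0,\infty);H_{\rm w})$ such that
\[
 \langle\theta(t),\varphi\rangle=\langle\theta_0,\varphi\rangle+\int_0^t\langle N(\theta(\tau)),\varphi\rangle\dd\tau
 \qquad\text{for all }t\ge0,\ \varphi\in C_c^\infty(\Om).
\]
It is admissible if $\Ham(\theta(t))\le\Ham(\theta_0)$ for all $t\ge0$.
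\end{definition}

The symmetrized transport form of \cite{CIN} and the form $\langle N(\theta),\varphi\rangle$ agree for $\theta\in C_c^\infty$, and both are continuous on $L^{4/3,2}$. For solutions which are locally in time bounded in $L^{4/3,2}$, Definition~\ref{def:weak} is therefore equivalent to the one used there.

\subsection{Main theorems}

\begin{theorem}[Weak solutions in the energy space]\label{thm:main}
Let $\Om\subset\R^2$ be a nonempty open set and let $\theta_0\in\dot H^{-1/2}(\Om)$. There are $T_*\in[0,\infty]$ and an admissible weak solution $\theta$ with datum $\theta_0$ such that
\begin{equation}\label{eq:conservation}
 \Ham(\theta(t))=\Ham(\theta_0)\qquad\text{for every }t\ge0,\ t\ne T_* .
\end{equation}
The solution is strongly continuous in $H$ at every $t\ne T_*$. Moreover:
\begin{enumerate}[label=\textup{(\roman*)}]
\item every admissible weak solution with datum $\theta_0$ equals $\theta$ at all times $t\le T_*$;
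\item if $T_*<\infty$, there are infinitely many admissible weak solutions with datum $\theta_0$ satisfying \eqref{eq:conservation}, any two of which differ at every $t>T_*$;
\item if $T_*\in\{0,\infty\}$, or if some weak solution with datum $\theta_0$ conserves the Hamiltonian at all times, then \eqref{eq:conservation} holds for every $t\ge0$ and $\theta\in C([0,\infty);H)$.
\end{enumerate}
\end{theorem}

The class of data cannot be enlarged, since the Hamiltonian is finite only on $H$. We do not know whether the Hamiltonian can really drop at $T_*$. By (i), this is a question about the equation rather than about our construction: if it drops, then no solution with that datum is conservative at all times. By (iii) and \cite{CIN}, there is no drop for $L^{4/3,2}$ data in the plane or in a smooth bounded domain.

The next result extends the high amplitude bounds of \cite{CIN}, with an arbitrarily small loss, to spaces which do not control the Hamiltonian.

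\begin{theorem}[Beyond the Lorentz endpoint]\label{thm:lorentz}
Let $\Om$ be the plane or a smooth bounded domain. Let $Y=L^{4/3,s}(\Om)$ with $2<s\le\infty$, or $Y=L^p(\Om)$ with $1\le p<4/3$. For every $\theta_0\in Y\cap H$ and $\epsilon>0$ there is an admissible weak solution with datum $\theta_0$ which conserves the Hamiltonian at all times but at most one, and satisfies
\begin{equation}\label{eq:tail}
 \|(|\theta(t)|-M)_+\|_Y\le\|(|\theta_0|-M)_+\|_Y+\epsilon
 \qquad\text{for all }t\ge0,\ M\ge0 .
\end{equation}
In particular, $\sup_t\|\theta(t)\|_Y\le\|\theta_0\|_Y+\epsilon$.
\end{theorem}

The possible exceptional time in Theorem~\ref{thm:lorentz} may be later than $T_*$. In bounded domains we can exclude the exception for nonnegative measures of finite energy, the analogue of the data in Delort's theorem \cite{Delort}.

\begin{theorem}[Nonnegative data]\label{thm:positive}
Let $\Om$ be a smooth bounded connected domain, and let $\theta_0\in H$ be nonnegative and nonzero. Then $T_*=0$. Hence there are infinitely many weak solutions in $C([0,\infty);H)$ with datum $\theta_0$ which conserve the Hamiltonian at every time.
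\end{theorem}

These solutions are not claimed to remain nonnegative. Their nonuniqueness comes from the boundary, as in \cite{BSW}. For general data, the exceptional instant can be exchanged for either of the following properties.

\begin{corollary}\label{cor:variants}
Let $\Om$ and $\theta_0$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a weak solution with datum $\theta_0$ for which $\Ham(\theta(t))$ is nonincreasing on $[0,\infty)$.
\item For every $\epsilon>0$ there is a weak solution $\theta\in C([0,\infty);H)$ with datum $\theta_0$ such that $0\le\Ham(\theta(t))-\Ham(\theta_0)\le\epsilon$ for all $t$, and $\Ham(\theta(t))=\Ham(\theta_0)$ outside an interval of length $\epsilon$.
\end{enumerate}
\end{corollary}

\subsection{Main ideas and organization}

Weak limits of approximate solutions solve \eqref{eq:sqg} up to a defect. As long as no such limit loses energy, the defect vanishes. Once energy is lost, we restart from the lower level and take convex combinations. This creates a reserve of energy, which pays for a regularization at a time-dependent scale and then for convex integration. Restarting, combining and regularizing in this way is the strategy of \cite{DW}.

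For SQG this plan requires two constants to match. The defect must be bounded by the lost Hamiltonian, and it must be possible to cancel it by spending no more than that amount. A commutator estimate with an unspecified constant is not enough. We obtain the first bound by writing the nonlinearity through the harmonic extension of the stream function. The extension \cite{CS} has been used in a similar way to define stress tensors for Riesz interactions \cite{Duerinckx,Chaudhuri}. The second bound comes from waves with a single direction of oscillation, as in \cite{BSV,IM}.

We measure defects in a quotient of $L^1$. With this norm it suffices to regularize in time, so the boundary causes no difficulty. To control Lorentz norms we concentrate the waves into moving packets and spread their energy over many scales. The packets and their time corrector are modeled on the intermittent jets of \cite{BCV}; related constructions appear in \cite{BC,BJN}.

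Section~\ref{sec:flux} contains the stress estimates. Relaxed solutions are constructed and regularized in Section~\ref{sec:relaxed}, and the packets are built in Section~\ref{sec:packets}. Section~\ref{sec:proof} proves Theorems~\ref{thm:main} and~\ref{thm:lorentz} and Corollary~\ref{cor:variants}. Theorem~\ref{thm:positive} is proved in Appendix~\ref{app:positive}.

\section{The Hamiltonian flux and stress estimates}\label{sec:flux}

We represent trace-free symmetric stresses by complex functions. Put $D=\partial_1+i\partial_2$ and $\bar D=\partial_1-i\partial_2$, so that $D\bar D=\Delta$. For a complex distribution $S$ and a real test function $\varphi$, set
\[
 \cL S=-\tfrac12\im(\bar D^2S),\qquad [\varphi]=\tfrac12\|\bar D^2\varphi\|_{L^\infty}.
\]
If $h$ is real, then
\begin{equation}\label{eq:identities}
 \cL h=\partial_1\partial_2h,\qquad \cL(D^2h)=0,\qquad \cL(-2iD^2h)=\Delta^2h .
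\end{equation}
Let $Z=\cL\bigl(L^1(\Om;\C)\bigr)\subset\mathcal D'(\Om)$, with the quotient norm
\[
 \|F\|_Z=\inf\{\|S\|_{L^1}:\ \cL S=F\}.
\]
This is a Banach space, and $|\langle F,\varphi\rangle|\le[\varphi]\|F\|_Z$.

\subsection{The flux}

For $f=\Lam\psi$ with $\psi\in H_0^1$, let $\Psi(\cdot,z)=e^{-z\Lam}\psi$ and $Wf=D\Psi$. The function $Wf$ is harmonic in $(x,z)\in\Om\times(0,\infty)$. By the spectral theorem,
\begin{equation}\label{eq:isometry}
 \|Wf\|_{L^2(\Om\times(0,\infty))}^2=\int_0^\infty\|\Lam e^{-z\Lam}\psi\|_{L^2}^2\dd z=\Ham(f).
\end{equation}
Thus $W$ extends to $H$, and both properties persist. For $f,g\in H$ we define
\[
 N(f,g)=\cL\int_0^\infty Wf\,Wg\dd z,\qquad N(f)=N(f,f).
\]

\begin{proposition}[Sharp control of the nonlinearity]\label{prop:flux}
The symmetric bilinear map $N:H\times H\to Z$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
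\item $N(f)=-\nabla\cdot(f\,\nabla^\perp\Lam^{-1}f)$ for $f\in L^2\cap H$.
\item $\|N(f,g)\|_Z\le\Ham(f)^{1/2}\Ham(g)^{1/2}$.
\item If $w_n\rightharpoonup0$ in $H$, then $\|N(f,w_n)\|_Z+|\Ham(f,w_n)|\to0$, uniformly for $f$ in compact subsets of $H$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let first $f=\Lam\psi$ with $\psi\in H_0^1$. For $\varphi\in C_c^\infty(\Om)$ put
\[
 J(z)=-\int_\Om\partial_z\Psi\,\nabla^\perp\Psi\cdot\nabla\varphi\dd x .
\]
Then $J(0+)=\int f\,\nabla^\perp\psi\cdot\nabla\varphi\dd x$ and $J(\infty)=0$. Integrals of the form $\int\nabla^\perp h\cdot\nabla\varphi\dd x$ vanish. Using this for $h=(\partial_z\Psi)^2$ and $h=|\nabla\Psi|^2$, together with $\partial_z^2\Psi=-\Delta\Psi$, we get
\[
 J'(z)=\int_\Om\Delta\Psi\,\nabla^\perp\Psi\cdot\nabla\varphi\dd x
 =-\sum_{k=1}^2\int_\Om\partial_k\Psi\,\nabla^\perp\Psi\cdot\nabla\partial_k\varphi\dd x .
\]
With subscripts denoting derivatives,
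\[
 \sum_k\Psi_k\nabla^\perp\Psi\cdot\nabla\varphi_k
 =\varphi_{12}(\Psi_1^2-\Psi_2^2)-(\varphi_{11}-\varphi_{22})\Psi_1\Psi_2
 =-\tfrac12\im\bigl((D\Psi)^2\bar D^2\varphi\bigr).
\]
Integration in $z$ gives $J(0+)=\langle N(f),\varphi\rangle$. For general $f\in L^2\cap H$, apply this to $\one_{\{\Lam>\epsilon\}}f$, which tends to $f$ in both spaces. This proves (i). Assertion (ii) follows from \eqref{eq:isometry} and the Cauchy--Schwarz inequality.

In (iii), the harmonic functions $Ww_n$ tend weakly to zero in $L^2$, hence locally uniformly by the mean value property. Therefore $|Ww_n|\rightharpoonup0$ in $L^2$, and $\|N(f,w_n)\|_Z\le\iint|Wf|\,|Ww_n|\to0$. Clearly $\Ham(f,w_n)\to0$. Uniformity on compact sets follows from (ii) and the boundedness of $w_n$.
\end{proof}

\subsection{Replacing measures by integrable stresses}

Weak limits produce stresses which are only measures. The next lemma replaces them by functions with no loss in the constant. The localization is that of the Meyers--Serrin density theorem.

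\begin{lemma}\label{lem:measure}
Let $f\in H$, $G\in Z$ and $A\ge0$. If $|\langle f-G,\varphi\rangle|\le A[\varphi]$ for all $\varphi\in C_c^\infty(\Om)$, then $f\in Z$ and $\|f-G\|_Z\le A$.
\end{lemma}

\begin{proof}
The Hahn--Banach and Riesz theorems give a complex measure $\mu$ on $\Om$ with $|\mu|(\Om)\le A$ and $\cL\mu=f-G$. Write $G=\cL S$ with $S\in L^1$.

We claim that for each real $\chi\in C_c^\infty(\Om)$ there is $S_\chi\in L^1$, compactly supported in $\Om$, with $\cL S_\chi=\cL(\chi\mu)$. Put $M=\mu+S$ and $m=\chi M$. Since $\cL M=f$,
\[
 \cL m=\chi f-\tfrac12\im\bigl(2\bar D((\bar D\chi)M)-(\bar D^2\chi)M\bigr).
\]
Here $\chi f$ is a compactly supported element of $H^{-1}(\R^2)$. Thus $\cL m$ is a sum of derivatives of order at most one of compactly supported finite measures. Let $\Gamma=(8\pi)^{-1}|x|^2\log|x|$ be the fundamental solution of $\Delta^2$, and write $\Gamma*\bar D^2m=g_1+ig_2$ with $g_1,g_2$ real. Then
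\[
 m=D^2g_1+iD^2g_2,\qquad g_2=-2\,\Gamma*\cL m .
\]
The derivatives of $\Gamma$ of order at most three are locally integrable, so $D^2g_2\in L^1_{\rm loc}$. Choose a real $\zeta\in C_c^\infty(\Om)$ equal to one near $\supp\chi$. The distribution $m-D^2(\zeta g_1)$ equals $iD^2g_2$ near $\supp\chi$, is smooth outside $\supp\chi$, and has compact support in $\Om$. By \eqref{eq:identities}, $S_\chi=m-D^2(\zeta g_1)-\chi S$ proves the claim.

Now let $\chi_j\in C_c^\infty(\Om)$, $j\ge1$, be a nonnegative locally finite partition of unity, and let $\epsilon>0$. If $\eta_j$ is a nonnegative mollifier with sufficiently small support, then
\[
 S_j=(\chi_j\mu)*\eta_j+S_{\chi_j}-S_{\chi_j}*\eta_j
\]
is supported in $\Om$ and satisfies $\|S_j\|_{L^1}\le\int\chi_j\dd|\mu|+2^{-j}\epsilon$. Since $\cL$ commutes with convolution, $\cL S_j=\cL(\chi_j\mu)$. Hence $\cL\sum_jS_j=f-G$, and $\|\sum_jS_j\|_{L^1}\le A+\epsilon$.
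\end{proof}

\section{Relaxed solutions and uniform estimates}\label{sec:relaxed}

For $\varphi\in C_c^\infty(\Om)$ put
\[
 P_\varphi(f)=[\varphi]\,\Ham(f)-\langle N(f),\varphi\rangle .
\]
By Proposition~\ref{prop:flux}(ii), this is a nonnegative continuous quadratic form on $H$. It is therefore convex and weakly lower semicontinuous. The following notion is a version of the energy-variational solutions of \cite{EL}.

\begin{definition}[Relaxed solution]
Let $E$ be a bounded measurable function on $[t_0,\infty)$. We call $\theta\in C([t_0,\infty);H_{\rm w})$ a relaxed solution with budget $E$ if, for all $t_0\le s<t$ and $\varphi\in C_c^\infty(\Om)$,
\begin{equation}\label{eq:relaxed}
 \langle\theta(t)-\theta(s),\varphi\rangle+\int_s^tP_\varphi(\theta)\dd\tau\le[\varphi]\int_s^tE\dd\tau .
\end{equation}
\end{definition}

Such a function $\theta$ is strongly measurable, because $H$ is separable. Thus $\int_s^tN(\theta)\dd\tau$ is a Bochner integral in $Z$. Using both signs of $\varphi$ and Lemma~\ref{lem:measure}, we see that \eqref{eq:relaxed} is equivalent to
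\begin{equation}\label{eq:relaxed-Z}
 \Bigl\|\theta(t)-\theta(s)-\int_s^tN(\theta)\dd\tau\Bigr\|_Z\le\int_s^t\bigl(E-\Ham(\theta)\bigr)\dd\tau .
\end{equation}
In particular $\Ham(\theta)\le E$ almost everywhere. If $E$ is nonincreasing, this holds everywhere, by weak lower semicontinuity. A weak solution with $\Ham(\theta)\le E$ is a relaxed solution. Conversely, a relaxed solution is a weak solution on any interval where $\Ham(\theta)=E$ almost everywhere.

Budgets can be increased, and relaxed solutions can be concatenated in time. By convexity of $P_\varphi$, a countable convex combination of relaxed solutions with uniformly bounded budgets is a relaxed solution, with the same combination of the budgets.

\subsection{Approximation and invariant sets}

Fix a countable set $\mathcal T=-\mathcal T\subset C_c^\infty(\Om)$ such that every test function is a $C^2$ limit of elements of $\mathcal T$ supported in a common compact set.

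\begin{lemma}\label{lem:compactness}
Let $\theta_n:[t_0,\infty)\to H$ be measurable and uniformly bounded, and let $E$ be bounded and measurable. Suppose that for all $s<t$ and $\varphi\in\mathcal T$,
\[
 \limsup_{n\to\infty}\Bigl(\langle\theta_n(t)-\theta_n(s),\varphi\rangle+\int_s^tP_\varphi(\theta_n)\dd\tau\Bigr)\le[\varphi]\int_s^tE\dd\tau .
\]
Then a subsequence converges weakly, at every time, to a relaxed solution with budget $E$.
\end{lemma}

\begin{proof}
Since $P_{\pm\varphi}\ge0$, we have $\limsup_n|\langle\theta_n(t)-\theta_n(s),\varphi\rangle|\le C_\varphi|t-s|$. A subsequence which converges weakly at all rational times therefore converges weakly at every time, and its limit is weakly continuous. Lower semicontinuity and Fatou's lemma give \eqref{eq:relaxed} for $\varphi\in\mathcal T$. It extends to all test functions by density.
\end{proof}

We call a closed convex set $\cK\subset H$ \emph{invariant} if every $f\in\cK$ is the initial value of a relaxed solution with values in $\cK$ and constant budget $\Ham(f)$.

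\begin{lemma}\label{lem:invariant}
The following sets are invariant:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H$, for every open set $\Om$;
\item $\{f\in H\cap L^1_{\rm loc}:\ f\prec h\}$, if $h\in L^1+L^\infty$ and $\Om$ is the plane or a smooth bounded domain;
\item $\{f\in H:\ f\ge0\}$, if $\Om$ is a smooth bounded domain.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $V_n$ be the span of the first $n$ elements of $\mathcal T$. We seek $\theta_n=\Lam\psi_n$ with $\psi_n(t)\in V_n$ such that
\[
 \langle\partial_t\theta_n,\varphi\rangle=\langle N(\theta_n),\varphi\rangle,\qquad
 \langle\theta_n(0),\varphi\rangle=\langle f,\varphi\rangle\qquad(\varphi\in V_n).
\]
The form $\langle\Lam\psi,\varphi\rangle$ is positive definite on $V_n$, so this is a system of ordinary differential equations. Its initial value is the orthogonal projection of $f$ onto $\Lam V_n$. By Proposition~\ref{prop:flux}(i), $\langle N(\theta_n),\psi_n\rangle=0$. Hence $\Ham(\theta_n(t))=\Ham(\theta_n(0))\le\Ham(f)$, the solution is global, and Lemma~\ref{lem:compactness} applies with $E=\Ham(f)$.

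(ii) and (iii). Let $\cK$ be either set. The condition $f\prec h$ says that $\int_A|f|\le\int_0^{|A|}h^*$ for all sets $A$ of finite measure. It is convex, and it is preserved under convergence in distributions by the Dunford--Pettis theorem. So $\cK$ is closed and convex in both cases.

We use the following result \cite[Theorem 1.1 and Sections 3.1, 5.1]{CIN}. In the plane or a smooth bounded domain, each $f\in L^{4/3,2}$ is the datum of a weak solution with constant Hamiltonian. At each time, this solution is a weak limit in $L^{4/3,2}$ of compositions of $e^{\epsilon\Delta}f$ with measure-preserving diffeomorphisms, along a sequence $\epsilon\to0$.

The heat semigroup is positive and contracts $L^1$ and $L^\infty$, so it preserves $\cK$. The solution just described therefore stays in $\cK$ if $f\in\cK\cap L^{4/3,2}$. This intersection is dense in $\cK$. Indeed, for $f\in\cK$ the functions $e^{\epsilon\Delta}f\in\cK\cap L^2$ tend to $f$ in $H$, which suffices in a bounded domain. In the plane we also multiply by $\chi(x/R)$, where $\chi\in C_c^\infty$, $0\le\chi\le1$, and $\chi=1$ near the origin. By scaling, these multiplications are uniformly bounded on $H$, and they tend strongly to the identity as $R\to\infty$. We conclude by applying Lemma~\ref{lem:compactness} to the solutions with data $f_n\in\cK\cap L^{4/3,2}$, $f_n\to f$.
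\end{proof}

\subsection{Averaging in time}

\begin{lemma}\label{lem:average}
Let $\theta$ be a relaxed solution on $[t_0,\infty)$ with nonincreasing budget $E$, and put $I=(t_0,\infty)$. Let $e\in C([t_0,\infty))$ satisfy
\begin{equation}\label{eq:reserve}
 \inf_J\,(e-E)>0\qquad\text{for every compact }J\subset I .
\end{equation}
Then there is $v\in C(I;H)$, with values in the closed convex hull of the range of $\theta$ and with $\partial_tv\in C(I;Z)$, such that on $I$
\begin{equation}\label{eq:strict}
 \Ham(v)+\|\partial_tv-N(v)\|_Z<e,\qquad
 \|v(t)-\theta(t_0)\|_Z\le2E(t_0)(t-t_0).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:relaxed-Z} and Proposition~\ref{prop:flux}(ii),
\begin{equation}\label{eq:lipschitz}
 \|\theta(t)-\theta(s)\|_Z\le E(t_0)|t-s| .
\end{equation}
Choose a continuous function $\gamma$ on $I$ with $0<\gamma\le e-E$, and set
\[
 h(t)=\int_{t_0}^t\min\Bigl\{1,\frac{\gamma(s)}{1+E(t_0)}\Bigr\}\dd s .
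\]
Let $\avg$ denote the average over $[t,t+h(t)]$, and define $v(t)=\avg\theta$. Then $v\in C(I;H)$. The second bound in \eqref{eq:strict} follows from \eqref{eq:lipschitz} and $h(t)\le t-t_0$. In the sense of distributions,
\[
 \partial_tv=\frac{\theta(t+h)-\theta(t)}h+\frac{h'}h\bigl(\theta(t+h)-v(t)\bigr).
\]
By \eqref{eq:lipschitz}, both terms are continuous in $Z$, and the second has norm at most $h'E(t_0)<\gamma$. Since $N$ and $\Ham$ are quadratic,
\[
 \|\avg N(\theta)-N(v(t))\|_Z=\|\avg N(\theta-v(t))\|_Z\le\avg\Ham(\theta-v(t))=\avg\Ham(\theta)-\Ham(v(t)).
\]
Together with \eqref{eq:relaxed-Z}, this gives
\[
 \Bigl\|\frac{\theta(t+h)-\theta(t)}h-N(v(t))\Bigr\|_Z\le\avg E-\Ham(v(t))\le E(t)-\Ham(v(t)).
\]
Hence $\Ham(v)+\|\partial_tv-N(v)\|_Z<E+\gamma\le e$.
\end{proof}

\section{Concentrated wave packets}\label{sec:packets}

We now show that a defect $F$ can be canceled at an energy cost arbitrarily close to $\|F\|_Z$, by a perturbation which is small in $L^1$ and in $L^{4/3,q}$ for a given $q>2$.

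\subsection{A single wave}

\begin{lemma}\label{lem:wave}
Let $\lambda,b>0$ and $0<\eta\le1$. Let $a\in C_c^\infty(\Om)$ be real, with $\|a\|_{L^2}\le b$ and $\|\nabla^ja\|_{L^2}\le b\eta\lambda^j$ for $1\le j\le4$. Then $A=2\lambda^{-7/2}\Delta^2(a\cos\lambda x_1)$ satisfies
\[
 \|N(A)-\cL(a^2)\|_Z+\Bigl|\Ham(A)-\int_\Om a^2\dd x\Bigr|\le Cb^2\eta ,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $h=a\cos\lambda x_1$, and let $\nu$ be its spectral measure for $\Lam$. Since $h\in C_c^\infty(\Om)$, we have $A=2\lambda^{-7/2}\Lam^4h$ and $WA=2\lambda^{-7/2}D\Lam^3e^{-z\Lam}h$. Therefore
\[
 \bigl\|WA-2\lambda^{-1/2}e^{-\lambda z}Dh\bigr\|_{L^2(\Om\times(0,\infty))}^2=4\int m(\sigma/\lambda)\dd\nu(\sigma),
\]
where
\[
 m(s)=s^2\int_0^\infty(s^3e^{-sz}-e^{-z})^2\dd z=s^2\Bigl(\frac{s^5}2-\frac{2s^3}{1+s}+\frac12\Bigr).
\]
The function $m$ is smooth and nonnegative, vanishes at $s=1$, and grows like $s^7$. Hence $m(s)\le C(s^4-1)^2$ for $s\ge0$, and the integral is at most
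\[
 C\|(\lambda^{-4}\Delta^2-1)h\|_{L^2}^2\le Cb^2\eta^2 .
\]
The term of $2\lambda^{-1/2}e^{-\lambda z}Dh$ containing $Da$ also has norm at most $Cb\eta$. Thus
\[
 WA=-2\lambda^{1/2}e^{-\lambda z}a\sin\lambda x_1+O_{L^2}(b\eta).
\]
Both $\int_0^\infty(WA)^2\dd z$ and $\int_0^\infty|WA|^2\dd z$ are then equal to $a^2-a^2\cos2\lambda x_1+O_{L^1}(b^2\eta)$. Finally,
\[
 a^2\cos2\lambda x_1=-(2\lambda)^{-2}D^2(a^2\cos2\lambda x_1)+O_{L^1}(b^2\eta).
\]
The first term on the right has integral zero and is annihilated by $\cL$.
\end{proof}

\subsection{Moving packets}

\begin{lemma}\label{lem:packet}
Let $\alpha\in C_c^\infty(\Om)$ be real, let $\xi\in\C$ with $|\xi|=1$, and let $\epsilon>0$. There is $K\ge1$ with the following property. For all small $r>0$ there is a smooth real function $U_r\in C^1(\R;Z)$, periodic in time and supported in $\R\times\supp\alpha$, such that at every time
\begin{gather}
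 \|\partial_tU_r-N(U_r)+\cL(\xi^2\alpha^2)\|_Z+\Bigl|\Ham(U_r)-\int_\Om\alpha^2\dd x\Bigr|\le\epsilon,\label{eq:packet-error}\\
 \|U_r\|_Z+\|U_r\|_{L^1}\le Kr^{1/2},\label{eq:packet-small}\\
 |U_r|\le Kr^{-3/2}\one_\Sigma+G,\qquad|\Sigma|\le Kr^2,\qquad\|G\|_{L^{4/3}}\le Kr^{1/4}.\label{eq:packet-shape}
\end{gather}
The set $\Sigma$ and the function $G\ge0$ depend on $r$ and on time.
\end{lemma}

\begin{proof}
A rotation of coordinates multiplies $D$ by a complex number of modulus one, and leaves $N$ and $Z$ unchanged. We may therefore assume $\xi=1$.

Fix a real $\beta\in C_c^\infty((-\frac12,\frac12))$ with $\int\beta^2=1$. For parameters $0<r<\ell\le1\le\kappa$, put
\[
 p(s)=\Bigl(\frac\ell r\Bigr)^{1/2}\sum_{k\in\mathbb Z}\beta\Bigl(\frac{s-k\ell}r\Bigr),\qquad
 \lambda=\frac\kappa r,\qquad\omega=\kappa r^{-3/2}.
\]
The function $p^2$ is $\ell$-periodic with mean one. So there is an $\ell$-periodic $\Pi$ with $\Pi''=p^2-1$, $|\Pi'|\le\ell$ and $|\Pi|\le\ell^2$. We define $U_r=A+B$ by
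\begin{gather*}
 a=\alpha(x)\,p(x_1)\,p(x_2-\omega t),\qquad A=2\lambda^{-7/2}\Delta^2(a\cos\lambda x_1),\\
 B=-\omega^{-1}\cL\bigl(\alpha^2\,p(x_1)^2\,\Pi'(x_2-\omega t)\bigr).
\end{gather*}
Below, $C$ depends only on $\alpha$ and $\beta$, while $C_\ell$ may also depend on $\ell$.

The set $\Sigma=\supp a(t,\cdot)$ has measure at most $C(r/\ell)^2$, and $|\nabla^ja|\le C\ell r^{-1-j}$ for $j\le4$. Hence $\|\nabla^ja\|_{L^2}\le Cr^{-j}$, and Lemma~\ref{lem:wave} gives
\begin{equation}\label{eq:A-error}
 \|N(A)-\cL(a^2)\|_Z+\Bigl|\Ham(A)-\int a^2\Bigr|\le C\kappa^{-1}.
\end{equation}
Direct differentiation and the last identity in \eqref{eq:identities} give
\begin{equation}\label{eq:A-size}
 |A|\le C_\ell\kappa^{1/2}r^{-3/2}\one_\Sigma,\qquad
 \|A\|_Z\le C_\ell\lambda^{-3/2}r,\qquad
 \|\partial_tA\|_Z\le C_\ell\lambda^{-3/2}\omega=C_\ell\kappa^{-1/2}.
\end{equation}

Next, we have
\[
 a^2-\alpha^2=\alpha^2p(x_1)^2\,\Pi''(x_2-\omega t)+\alpha^2\Pi''(x_1).
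\]
Applying $\cL$ to the first term gives $\partial_tB$. The second term equals $D^2(\alpha^2\Pi(x_1))+O_{L^1}(\ell)$. One integration by parts shows that each term has integral $O(\ell)$. Thus
\begin{equation}\label{eq:B-error}
 \|\partial_tB-\cL(a^2)+\cL(\alpha^2)\|_Z+\Bigl|\int a^2-\int\alpha^2\Bigr|\le C\ell .
\end{equation}

Clearly $\|B\|_Z\le C\omega^{-1}$. Since $\cL=\partial_1\partial_2$ on real functions, $B=B_1+B_2$ with
\[
 B_1=-\omega^{-1}\partial_1(a^2),\qquad
 B_2=-\omega^{-1}\partial_1\Bigl(p(x_1)^2\bigl(\partial_2(\alpha^2)\,\Pi'(x_2-\omega t)-\alpha^2\bigr)\Bigr).
\]
Here $|B_1|\le C_\ell\kappa^{-1}r^{-3/2}\one_\Sigma$. The function $B_2$ is bounded by $C_\ell\kappa^{-1}r^{-1/2}$ and is supported in a set of measure at most $C_\ell r$. These bounds and \eqref{eq:A-size} prove \eqref{eq:packet-small} and \eqref{eq:packet-shape}, with $G=|B_2|$ and with $K$ depending on $\ell$ and $\kappa$ but not on $r$.

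They also give $\|B\|_H\lesssim\|B\|_{L^{4/3}}\le C_\ell\kappa^{-1}$. Since $\Ham(A)\le C$, Proposition~\ref{prop:flux}(ii) implies
\[
 \|N(U_r)-N(A)\|_Z+|\Ham(U_r)-\Ham(A)|\le C_\ell\kappa^{-1}.
\]
Together with \eqref{eq:A-error}--\eqref{eq:B-error}, this bounds the left side of \eqref{eq:packet-error} by $C\ell+C_\ell\kappa^{-1/2}$ for all $r<\ell$. We choose $\ell$ small and then $\kappa$ large.
\end{proof}

\subsection{Superposition of scales}

Fix $2<q<\infty$ and write
\[
 \|w\|_\star=\|w\|_Z+\|w\|_{L^1}+\|w\|_{L^{4/3,q}} .
\]

\begin{proposition}[Perturbation]\label{prop:perturbation}
Let $I=(t_0,\infty)$, $v\in C(I;H)$, $F\in C(I;Z)$ and $g,\delta\in C(I)$, with $\|F\|_Z<g$ and $\delta>0$. There is $w\in C(I;H)\cap C^1(I;Z)$ such that, at every $t\in I$,
\begin{gather}
 \|\partial_tw-N(v+w)+N(v)+F\|_Z\le\delta,\label{eq:pert-F}\\
 |\Ham(v+w)-\Ham(v)-g|+|\Ham(w)-g|\le\delta,\label{eq:pert-g}\\
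 \|w\|_\star\le\delta .\label{eq:pert-small}
\end{gather}
\end{proposition}

\begin{proof}
It suffices to obtain the bounds with $C_q\delta$ in place of $\delta$.

We first decompose the defect. Call $(\cL(\xi^2\alpha^2),\int\alpha^2)$ an elementary pair if $\alpha$ and $\xi$ are as in Lemma~\ref{lem:packet}. For fixed $t$, write $F(t)=\cL S$ with $\|S\|_{L^1}<g(t)$. Approximate $S$ by a simple function $\sum\xi_k^2c_k^2\one_{A_k}$, with $c_k>0$ and disjoint sets $A_k$, and approximate $c_k\one_{A_k}$ in $L^2$ by test functions. This shows that $(F(t),\|S\|_{L^1})$ is a limit of finite sums of elementary pairs. Two pairs with the same $\alpha$ and with $\xi=1$ and $\xi=i$ add up to $(0,2\int\alpha^2)$. So $(F(t),g(t))$ is also such a limit.

By continuity, one finite sum approximates $(F,g)$ within $\delta$ in a neighborhood of $t$. Take a locally finite partition of unity $\sum\chi^2=1$ subordinate to these neighborhoods, with $\chi\in C_c^\infty(I)$ and $0\le\chi\le1$. Repeat each $\chi$ once for every term of the corresponding sum. We obtain a sequence $\chi_j$, $j\ge1$, with locally finite supports, and elementary pairs $(F_j,g_j)$, such that
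\begin{equation}\label{eq:decomposition}
 \Bigl\|F-\sum_j\chi_j^2F_j\Bigr\|_Z+\Bigl|g-\sum_j\chi_j^2g_j\Bigr|\le\delta .
\end{equation}

Put $\delta_j=2^{-j}\min_{\supp\chi_j}\delta$. Let $U_{j,r}$ and $K_j$ be given by Lemma~\ref{lem:packet} for the pair $(F_j,g_j)$ and $\epsilon=\delta_j$. Since $q>2$, we can choose an integer $n_j$ with
\begin{equation}\label{eq:n}
 K_j^{7/4}n_j^{1/q-1/2}\le\delta_j .
\end{equation}
With $\phi_j=n_j^{-1/2}\chi_j$ and radii $r_{ji}$ to be chosen, we set
\[
 w_{ji}(t)=\phi_j(t)\,U_{j,r_{ji}}\Bigl(\int_{t_0}^t\phi_j\dd s\Bigr),\qquad
 w=\sum_j\sum_{i=1}^{n_j}w_{ji}.
\]
The sum is locally finite in time. The change of time variable gives, with $U=U_{j,r_{ji}}$,
\[
 \partial_tw_{ji}-N(w_{ji})=\phi_j^2\bigl(\partial_tU-N(U)\bigr)+\phi_j'\,U .
\]

We choose the radii one at a time, in lexicographic order, with $r_{j,i+1}\le r_{ji}/2$. Let $y_{ji}$ be the sum of the terms preceding $w_{ji}$. We take $r_{ji}$ so small that $K_jr_{ji}^{1/4}\le\delta_j/n_j$ and, on $\supp\chi_j$,
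\begin{gather*}
 \|\partial_tw_{ji}-N(w_{ji})+\phi_j^2F_j\|_Z+|\Ham(w_{ji})-\phi_j^2g_j|\le2\delta_j/n_j,\\
 \|w_{ji}\|_Z+\|w_{ji}\|_{L^1}+\sum_{f\in\{v,\,y_{ji}\}}\bigl(\|N(f,w_{ji})\|_Z+|\Ham(f,w_{ji})|\bigr)\le\delta_j/n_j .
\end{gather*}
The first bound follows from \eqref{eq:packet-error} and \eqref{eq:packet-small}. For the second, note that $U_{j,r}$ is bounded in $H$ and tends to zero in $Z\cap L^1$ as $r\to0$, uniformly in time. Moreover, $v$ and $y_{ji}$ map $\supp\chi_j$ into compact subsets of $H$. So Proposition~\ref{prop:flux}(iii) applies.

Now
\[
 N(v+w)-N(v)=\sum_{j,i}\bigl(N(w_{ji})+2N(v+y_{ji},w_{ji})\bigr),
\]
and there are analogous expansions of $\Ham(v+w)-\Ham(v)$ and $\Ham(w)$. Also $\sum_j\delta_j\one_{\supp\chi_j}\le\delta$. Summing the preceding bounds and using \eqref{eq:decomposition}, we obtain \eqref{eq:pert-F}, \eqref{eq:pert-g}, and the $Z$ and $L^1$ parts of \eqref{eq:pert-small}.

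It remains to estimate the Lorentz norm. Fix $j$ and a time, and omit the index $j$. Let $\Sigma_i$ be the sets in \eqref{eq:packet-shape}, and put $f=\sum_{i=1}^nr_i^{-3/2}\one_{\Sigma_i}$. With the convention $r_0^{-3/2}=0$, the lacunarity of the radii gives $f\le2r_n^{-3/2}$ and
\[
 \bigl|\{f>2r_{i-1}^{-3/2}\}\bigr|\le\sum_{k\ge i}|\Sigma_k|\le2Kr_i^2\qquad(1\le i\le n).
\]
We split the integral in \eqref{eq:lorentz} at the levels $2r_i^{-3/2}$ and find
\[
 \|f\|_{L^{4/3,q}}^q\le C_q\sum_{i=1}^nr_i^{-3q/2}(Kr_i^2)^{3q/4}=C_qK^{3q/4}n .
\]
By \eqref{eq:packet-shape} and \eqref{eq:n},
\[
 \Bigl\|\sum_{i=1}^{n_j}w_{ji}\Bigr\|_{L^{4/3,q}}
 \le C_q\Bigl(K_j^{7/4}n_j^{1/q-1/2}+\sum_{i=1}^{n_j}K_jr_{ji}^{1/4}\Bigr)\le C_q\delta_j .
\]
Summation in $j$ completes the proof.
\end{proof}

\section{Convex integration and proof of the main theorems}\label{sec:proof}

\subsection{From relaxed solutions to weak solutions}

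\begin{proposition}\label{prop:integration}
Let $\theta$, $E$, $e$ and $v$ be as in Lemma~\ref{lem:average}, and let $\epsilon>0$. There are infinitely many weak solutions $\tilde\theta$ on $[t_0,\infty)$ with $\tilde\theta(t_0)=\theta(t_0)$ and
\[
 \Ham(\tilde\theta(t))=e(t),\qquad\|\tilde\theta(t)-v(t)\|_\star\le\epsilon\qquad\text{for every }t>t_0 .
\]
Any two of them differ at every $t>t_0$.
\end{proposition}

\begin{proof}
Let $\rho$ be continuous on $I$, with $0<\rho(t)\le\min\{\epsilon,t-t_0\}$. Starting from $v_0=v$, we construct functions $v_k\in C(I;H)$ such that
\[
 F_k=\partial_tv_k-N(v_k)\in C(I;Z),\qquad g_k=e-\Ham(v_k)>\|F_k\|_Z .
\]
For $k=0$ this is \eqref{eq:strict}. Given $v_k$, let $w_k$ be provided by Proposition~\ref{prop:perturbation} for $v_k$, $F_k/2$, $g_k/2$ and
\[
 \delta=\min\bigl\{\tfrac18(g_k-\|F_k\|_Z),\ 2^{-k-1}\rho\bigr\}.
\]
Set $v_{k+1}=v_k+w_k$. Then $\|F_{k+1}-F_k/2\|_Z\le\delta$ and $|g_{k+1}-g_k/2|\le\delta$. Consequently,
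\[
 g_{k+1}-\|F_{k+1}\|_Z\ge\tfrac14(g_k-\|F_k\|_Z)>0,\qquad
 g_{k+1}\le\tfrac58g_k,\qquad\Ham(w_k)\le g_k .
\]
Thus $g_k$, $\|F_k\|_Z$ and $\|w_k\|_H$ decay geometrically, locally uniformly on $I$. The sequence $v_k$ converges locally uniformly in $H$ to some $\tilde\theta$, with
\[
 \Ham(\tilde\theta)=e,\qquad\partial_t\tilde\theta=N(\tilde\theta),\qquad\|\tilde\theta-v\|_\star\le\rho\qquad\text{on }I .
\]
By \eqref{eq:strict}, $\|\tilde\theta(t)-\theta(t_0)\|_Z\to0$ as $t\downarrow t_0$. Since $e$ is bounded near $t_0$, this implies $\tilde\theta(t)\rightharpoonup\theta(t_0)$ in $H$. So $\tilde\theta$ is a weak solution with datum $\theta(t_0)$.

The function $\|\tilde\theta-v\|_Z$ is continuous on $I$. It is positive, because $\Ham(v)<\Ham(\tilde\theta)$. We can therefore repeat the construction with $\frac12\|\tilde\theta-v\|_Z$ in place of $\rho$, and continue indefinitely. At each $t>t_0$, the solutions obtained have strictly decreasing distances from $v(t)$.
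\end{proof}

\subsection{Conservation of the Hamiltonian}\label{subsec:conservation}

Let $\cK$ be an invariant set, let $\theta_0\in\cK$, and put $E_0=\Ham(\theta_0)$. Let $\cR$ be the set of relaxed solutions on $[0,\infty)$ with initial value $\theta_0$, values in $\cK$, and constant budget $E_0$. This set is nonempty and convex. With $\inf\emptyset=\infty$, define
\[
 T_\cK=\inf\{t\ge0:\ \Ham(\theta(t))<E_0\text{ for some }\theta\in\cR\}.
\]
If $\theta_1,\theta_2\in\cR$ and $t<T_\cK$, then $\theta_1(t)$, $\theta_2(t)$ and their midpoint all have Hamiltonian $E_0$. The parallelogram law gives $\theta_1(t)=\theta_2(t)$. By weak continuity, all elements of $\cR$ coincide for $t\le T_\cK$. By \eqref{eq:relaxed-Z}, their common restriction is a weak solution, and its Hamiltonian is $E_0$ for $t<T_\cK$. If $T_\cK=\infty$, this is the solution we want.

Suppose that $T_\cK<\infty$. Choose $t_j\ge T_\cK$ with $t_j\to T_\cK$, and $\theta_j\in\cR$, such that
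\[
 d_j=E_0-\Ham(\theta_j(t_j))>0\qquad(j\ge1).
\]
On $[t_j,\infty)$, replace $\theta_j$ by a relaxed solution in $\cK$ which starts from $\theta_j(t_j)$ and has budget $E_0-d_j$. This is possible because $\cK$ is invariant. Then
\begin{equation}\label{eq:combination}
 \theta^\flat=\sum_{j\ge1}2^{-j}\theta_j
 \qquad\text{has budget}\qquad
 E^\flat(t)=E_0-\sum_{j\ge1}2^{-j}d_j\one_{\{t\ge t_j\}},
\end{equation}
and belongs to $\cR$. The function $E^\flat$ is nonincreasing, and $E^\flat(t)<E_0$ for every $t>T_\cK$. Hence \eqref{eq:reserve} holds with $t_0=T_\cK$ and $e\equiv E_0$.

Proposition~\ref{prop:integration} now continues $\theta^\flat|_{[0,T_\cK]}$ in infinitely many ways to a global weak solution $\theta$. Each continuation is admissible and satisfies
\begin{equation}\label{eq:output}
 \Ham(\theta(t))=E_0\quad(t\ne T_\cK),\qquad
 \theta(t)=v(t)+w(t),\quad v(t)\in\cK,\quad\|w(t)\|_\star\le\epsilon\quad(t\ge0).
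\end{equation}
Here $w(t)=0$ for $t\le T_\cK$. In particular, \eqref{eq:output} also holds when $T_\cK=\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\cK=H$ and $T_*=T_H$. We have just proved \eqref{eq:conservation} and (ii). Every admissible weak solution with datum $\theta_0$ belongs to $\cR$, which gives (i). If $T_*\in\{0,\infty\}$, there is no exceptional time. Otherwise, a solution which conserves the Hamiltonian at all times is admissible, so it agrees with $\theta$ at $T_*$, and $\Ham(\theta(T_*))=E_0$. Finally, a weakly continuous curve in a Hilbert space is strongly continuous wherever its norm is continuous. This proves (iii) and the continuity statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lorentz}]
Let $\cK$ be the set in Lemma~\ref{lem:invariant}(ii) with $h=\theta_0$. Choose $2<q<\infty$, with $q\le s$ if $Y=L^{4/3,s}$. Then $\|w\|_Y\le C_Y\|w\|_\star$. We use \eqref{eq:output} with $\epsilon/C_Y$ in place of $\epsilon$. The identity
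\[
 \int_0^\sigma(f^*-M)_+=\sup_{0\le\sigma'\le\sigma}\int_0^{\sigma'}(f^*-M)
\]
shows that $v(t)\prec\theta_0$ implies $(|v(t)|-M)_+\prec(|\theta_0|-M)_+$. Since $(|\theta|-M)_+\le(|v|-M)_++|w|$, we obtain \eqref{eq:tail}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:variants}]
(a) By Theorem~\ref{thm:main}, every datum has a weak solution whose Hamiltonian is constant on some interval $[0,\tau)$ with $\tau>0$. Order by extension the weak solutions with datum $\theta_0$ which are defined on intervals $[0,T)$ and have nonincreasing Hamiltonian. Zorn's lemma gives a maximal one. Suppose that its $T$ is finite. The solution is bounded in $H$ and Lipschitz in $Z$, so it has a weak limit at $T$. The Hamiltonian of this limit is at most $\lim_{t\uparrow T}\Ham(\theta(t))$. Restarting from the limit contradicts maximality.

(b) We may assume $0<T_*<\infty$. Put $t_0=\max\{0,T_*-\epsilon/2\}$. Choose a continuous $e$ with $E_0<e\le E_0+\epsilon$ on $(t_0,t_0+\epsilon)$ and $e=E_0$ elsewhere. Since $t_0+\epsilon>T_*$, the budget $E^\flat$ in \eqref{eq:combination} satisfies \eqref{eq:reserve}. We continue $\theta^\flat|_{[0,t_0]}$ by Proposition~\ref{prop:integration}. Since $t_0<T_*$, the resulting solution has Hamiltonian $e(t)$ for every $t\ge0$. It is therefore strongly continuous.
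\end{proof}

\appendix

\section{Nonnegative data in bounded domains}\label{app:positive}

A nonnegative scalar has a stream function which vanishes only to first order at the boundary. This allows us to remove energy near the boundary at a much smaller cost in stress.

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
We use the notation of Section~\ref{subsec:conservation} with $\cK=H$. Suppose that $T_*>0$, and let $\theta$ be the common value of the elements of $\cR$ on $[0,T_*)$. By Lemma~\ref{lem:invariant}(iii), $\theta(t)\ge0$. Choose $0\le\varphi_0\in C_c^\infty(\Om)$ with $\langle\theta_0,\varphi_0\rangle=2$. Then $\langle\theta(t),\varphi_0\rangle\ge1$ for small $t$.

For small $\sigma>0$, let $x_\sigma\in\Om$ be at distance $2\sigma^3$ from $\partial\Om$, and put $f_\sigma=b\,\one_{B(x_\sigma,\sigma^3)}$ with $b>0$. By Hopf's lemma, the Dirichlet heat kernel satisfies
\[
 H_D(t,x,y)\ge c\dist(y,\partial\Om)\qquad(1\le t\le2,\ x\in\supp\varphi_0,\ y\in\Om).
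\]
The formula $\Lam^{-1}=\pi^{-1/2}\int_0^\infty t^{-1/2}e^{t\Delta}\dd t$ then gives $\Lam^{-1}f_\sigma\ge cb\sigma^9\varphi_0$ in $\Om$. A nonnegative element of $H$ pairs nonnegatively with nonnegative functions in $H_0^1$, so $\langle\theta(\sigma),\Lam^{-1}f_\sigma\rangle\ge cb\sigma^9$. By \eqref{eq:embedding}, $\Ham(f_\sigma)\le Cb^2\sigma^9$. Fixing $b$ small, we obtain $c_1>0$ such that
\begin{equation}\label{eq:gain}
 \Ham(\theta(\sigma)-f_\sigma)=E_0-\langle\theta(\sigma),\Lam^{-1}f_\sigma\rangle+\Ham(f_\sigma)\le E_0-c_1\sigma^9 .
\end{equation}

For $\varphi\in C_c^\infty(\Om)$, the Calder\'on--Zygmund inequality gives $\|\nabla^2\varphi\|_{L^4}\le C\|\bar D^2\varphi\|_{L^4}\le C[\varphi]$. Since $\varphi$ and $\nabla\varphi$ vanish on $\partial\Om$, Morrey's inequality implies $|\varphi(x)|\le C[\varphi]\dist(x,\partial\Om)^{3/2}$. Hence
\begin{equation}\label{eq:cost}
 |\langle f_\sigma,\varphi\rangle|\le C_1\sigma^{21/2}[\varphi].
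\end{equation}

Fix $0<T<T_*$ so small that \eqref{eq:gain} and \eqref{eq:cost} hold for $0<\sigma\le T$, and that $C_1T^{1/2}<c_1/10$. Let $\theta^\sigma$ equal $\theta$ on $[0,\sigma)$. On $[\sigma,\infty)$, let it be a relaxed solution starting from $\theta(\sigma)-f_\sigma$, with budget $E_0-c_1\sigma^9$. Then $\theta^\sigma$ satisfies \eqref{eq:relaxed} with budget $E_0-c_1\sigma^9\one_{[\sigma,\infty)}$, provided that we add $C_1\sigma^{21/2}[\varphi]$ to the right side when $s<\sigma\le t$.

By convexity and the convergence of Riemann sums, the averages $n^{-1}\sum_{i=1}^n\theta^{iT/n}$ satisfy the hypothesis of Lemma~\ref{lem:compactness} with
\[
 E(t)=E_0-\frac{c_1}{10T}\min\{t,T\}^{10}+\frac{C_1}T\,t^{21/2}\one_{\{t\le T\}} .
\]
Our choice of $T$ gives $E(t)<E_0$ for all $t>0$. The limit is therefore an element of $\cR$ whose Hamiltonian is less than $E_0$ at almost every positive time. This contradicts $T_*>0$. The remaining assertions follow from Theorem~\ref{thm:main}.
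\end{proof}

\end{document}
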